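\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{algorithm,algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\pE}{\widetilde{\mathbf{E}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}

\begin{document}
\title{Polynomial Time Approximation Schemes for Testable Learning\\ of Halfspaces and Functions of Halfspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a polynomial time approximation scheme for testable agnostic learning of general halfspaces under the Gaussian distribution. On every input distribution the algorithm either rejects or returns a classifier of error at most $(1+\mu)\OPT+\epsilon$, and it accepts when the examples are Gaussian. For fixed $\mu$ the runtime is polynomial in the dimension and in $1/\epsilon$. The best earlier guarantee in polynomial time was $\tilde O(\OPT)+\epsilon$, so even a constant ratio was open. The scheme extends to arbitrary functions of a fixed number of halfspaces, to strongly log-concave distributions and to the Boolean cube. Following Karpinski and Schudy, we obtain relative error by running an additive error algorithm on a part of the instance whose size is proportional to the optimum. The main new ingredient is an additive error algorithm that works on an arbitrary such part, in time polynomial in the reciprocal of its mass.
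\end{abstract}

\section{Introduction}\label{sec:intro}

Testable learning was proposed by Rubinfeld and Vasilyan~\cite{RV23} to repair a weakness of noise tolerant learning algorithms: their guarantees rest on distributional assumptions that the user cannot check. The input is a stream of independent examples $(x,b)$ from an unknown distribution $\cD$ on $\R^n\times\{-1,1\}$. The error of a classifier $h$ is $\err(h)=\Pr[h(x)\ne b]$. A \emph{halfspace} is a classifier $\sign(w\cdot x+\theta)$, and $\OPT$ is the infimum of the errors of halfspaces. A \emph{tester-learner with error $E$} for a reference distribution $\nu$ either rejects or returns a classifier, subject to two conditions.
\begin{itemize}
\item For \emph{every} $\cD$, the probability that it returns a classifier of error greater than $E$ is at most $1/10$.
\item If $x$ has distribution $\nu$ then, whatever the labels are, it rejects with probability at most $1/10$. We say that it \emph{accepts} $\nu$.
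\end{itemize}
As in \cite{GKSV24,DKKLZ23,DKLZ24}, the decision to reject may depend on the labels.

For Gaussian $\nu$ and halfspaces through the origin, error $O(\OPT)+\epsilon$ is achievable in polynomial time \cite{GKSV24,DKKLZ23}. With arbitrary thresholds the polynomial time bound went from $\tilde O(\sqrt{\OPT})+\epsilon$ \cite{DKLZ24} to $\tilde O(\OPT)+\epsilon$ \cite{DKM26}, and a constant ratio was known only in quasi-polynomial time~\cite{DKM26}. We show that every ratio above one is achievable.

\begin{theorem}\label{thm:half}
For all $\mu,\epsilon\in(0,1)$, general halfspaces have a tester-learner for the standard Gaussian distribution with error $(1+\mu)\OPT+\epsilon$ and runtime $(n/\epsilon)^{\mathrm{poly}(1/\mu)}$.
\end{theorem}

The plan of the algorithm comes from the approximation schemes of Karpinski and Schudy~\cite{KS09} for the Gale-Berlekamp game and dense constraint satisfaction. They fix the \emph{clear-cut} variables, show that the number of remaining \emph{tricky} variables is proportional to the optimum, and only then call an additive error algorithm. We do the same with examples in place of variables.

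The method is not specific to one halfspace or to the Gaussian. Let $\cC_k$ be the class of functions $F(h_1(x),\dots,h_k(x))$, where the $h_i$ are halfspaces and $F$ is any Boolean function, and let $\OPT_k=\inf_{f\in\cC_k}\err(f)$. We allow two kinds of \emph{reference distribution}.
\begin{itemize}
\item The \emph{continuous case}: $\nu$ has mean zero, identity covariance and density $e^{-U}$, where $U(x)-c|x|^2/2$ is convex for a fixed constant $c>0$. The algorithm can sample from $\nu$.
\item The \emph{cube case}: $\nu$ is uniform on $\{-1,1\}^n$, and all examples lie in $\{-1,1\}^n$.
\end{itemize}
We write $D\le\Lambda\nu$ if $D(A)\le\Lambda\nu(A)$ for every event $A$. Our general result is the following.

\begin{theorem}\label{thm:main}
Let $\nu$ be a reference distribution. For all $k,\Lambda\ge1$ and $\mu,\epsilon\in(0,1)$ there is a tester-learner with error $(1+\mu)\OPT_k+\epsilon$ and runtime $(n\Lambda/\epsilon)^{(2k/\mu)^{O(k)}}$ that accepts every distribution $D\le\Lambda\nu$.
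\end{theorem}

Theorem~\ref{thm:half} is the case $k=\Lambda=1$. The exponent is unlikely to be independent of $\mu$. Taking $\mu=\epsilon$ gives error $\OPT+2\epsilon$, and for this statistical query algorithms need complexity $n^{\Omega(1/\epsilon^2)}$ even when the examples are promised to be Gaussian~\cite{DKPZ21}.

Theorem~\ref{thm:main} applies to intersections of $k$ halfspaces and to decision trees with $k$ linear tests. With $\Lambda=\mathrm{poly}(n)$, a single polynomial time algorithm accepts the Gaussian truncated to any unknown set of mass $1/\Lambda$. Another accepts all distributions on the cube with min-entropy at least $n-\log_2\Lambda$.

The additive error algorithm that we need did not exist, and most of the paper is spent on it. The important feature of the next statement is that the dependence on $\Lambda$ is polynomial.

\begin{theorem}\label{thm:add}
Let $\nu$ be a reference distribution. For all $k,\Lambda\ge1$ and $\alpha,\delta\in(0,1)$ there is a tester-learner with error $\OPT_k+\alpha$ and runtime $(n\Lambda)^{(2k/\alpha)^{O(k)}}\delta^{-O(1)}$ that accepts every $D\le\Lambda\nu$. Its output lies in $\cC_k$, and both of its failure probabilities are at most $\delta$.
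\end{theorem}

The classifier in Theorems~\ref{thm:half} and~\ref{thm:main} is built from $O(1/\epsilon^2)$ members of $\cC_k$ and need not belong to $\cC_k$ itself. The exponents are large and we have not tried to reduce them.

\bigskip

Sections~\ref{sec:mult} and~\ref{sec:multAnalysis} derive Theorem~\ref{thm:main} from Theorem~\ref{thm:add}. Sections~\ref{sec:add} and~\ref{sec:addAnalysis} prove Theorem~\ref{thm:add}.

\subsection*{Related Work}

The first tester-learners combine moment matching with polynomial regression \cite{RV23,GKK23}. They reach error $\OPT+\epsilon$, also for functions of halfspaces~\cite{GKK23}, but the exponent of $n$ grows with $1/\epsilon$. Constant ratios for halfspaces through the origin are due to Gollakota, Klivans, Stavropoulos and Vasilyan \cite{GKSV24,GKSV23} and to Diakonikolas, Kane, Kontonis, Liu and Zarifis~\cite{DKKLZ23}. The closest work to ours is that of Diakonikolas, Kane and Ma~\cite{DKM26}, quoted above. Their tester-learner handles every fixed log-concave distribution, which is a wider family than our continuous case. We improve on it for the Gaussian and the other strongly log-concave distributions.

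More is known when the distribution is promised rather than tested. Kalai, Klivans, Mansour and Servedio~\cite{KKMS08} gave additive error algorithms. Awasthi, Balcan and Long~\cite{ABL17} obtained a constant ratio by localizing to a band around the current hyperplane. Daniely~\cite{Dan15} obtained an approximation scheme on the sphere by running regression inside such a band, which is the same principle as in~\cite{KS09}. He asked for extensions to the cube and to functions of halfspaces, and Theorem~\ref{thm:main} covers both in the more demanding testable model. On the cube, Chandrasekaran, Klivans, Stavropoulos and Vasilyan~\cite{CKSV25} find a halfspace of error $O(\OPT^{1/25})+\epsilon$ in polynomial time. Diakonikolas, Iakovidis, Kane and Ma~\cite{DIKM26} use boosting to learn functions of halfspaces when the distribution is promised to be smooth with respect to the Gaussian.

We borrow several tools. The outer loop is Feldman's agnostic boosting~\cite{Fel10}, including its balancing step and its conversion of additive into relative error; see also~\cite{KK09}. Finding a small subspace and averaging over its complement is the approach to proper learning in \cite{DKKTZ21,TV26}. Growing the subspace by conditioning on cells and labels appears in~\cite{DIKZ25}. Our couplings are those of Marton~\cite{Mar96} and Talagrand~\cite{Tal96}, and we search for them with the moment relaxation~\cite{Las01}. The volume argument in \textsc{Jump} resembles the construction of barycentric spanners~\cite{AK04}.

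\section{Relative Error Algorithm}\label{sec:mult}
\subsection{Intuition}

Suppose we hold a predictor $H$ with values in $[-1,1]$. Regard an example $(x,b)$ as clear-cut if $H(x)=b$, and in general as tricky to the extent $(1-bH(x))/2$. Run an additive error algorithm on the tricky examples alone. If it finds a classifier correlated with their labels, use it to improve $H$.

If it finds none, then the optimal classifier errs on nearly half of the tricky examples, so their mass is $O(\OPT)$. An additive error of $\alpha$ on them is therefore an error of $O(\alpha\OPT)$ on the whole instance. This is the accounting of~\cite{KS09}. Our setting differs from theirs in two respects.
\begin{enumerate}
\item Additive error algorithms for constraint satisfaction work on all instances. Those for halfspaces need a well-behaved distribution, whereas the tricky examples are selected with the help of adversarial labels. All we know is that they have mass $\Omega(\epsilon)$, so that their distribution is at most $O(1/\epsilon)$ times the original one.
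\item The additive error algorithm must notice when even this fails.
\end{enumerate}
Theorem~\ref{thm:add} deals with both.

\subsection{Model}

We take $n\ge2$, and $\sign(z)=1$ if $z>0$ and $-1$ otherwise. The \emph{marginal} of $\cD$ is the distribution $D$ of $x$. The \emph{normal} of an affine function $\ell(x)=w\cdot x+\theta$ is $w$. We identify the halfspace $\sign\ell$ with the set $\{\ell>0\}$. We allow $w=0$, so the empty set and the whole space are halfspaces. For a subspace $V$ we write $\Pi_V$ for the orthogonal projection onto $V$ and $d(w,V)=|w-\Pi_Vw|$, where $|\cdot|$ is the Euclidean norm. The \emph{projection} of $\ell$ on $V$ is the function $(\Pi_Vw)\cdot x+\theta$.

Since examples are real vectors, runtime counts samples and operations on real numbers, with eigendecomposition taking polynomial time. Constants may depend on the number $c$ in the definition of $\nu$.

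For a function $H$ with values in $[-1,1]$ define
\[
\omega(x,b)=\frac{1-bH(x)}2,\qquad T=\E\,\omega,\qquad \Gamma(g)=\E[(b-H(x))g(x)].
\]
We call $T$ the \emph{tricky mass}. The \emph{tricky distribution} $\cD_H$ is sampled by drawing from $\cD$ and keeping the example with probability $\omega(x,b)$. Let $\err_H$ denote error under $\cD_H$. Since $b-H=2b\omega$, every classifier $g$ satisfies
\begin{equation}\label{eq:gamma}
\Gamma(g)=2T\,(1-2\err_H(g)).
\end{equation}

\subsection{Algorithm}

In Algorithm~\ref{alg:mult} each estimate and each call has failure probability $\delta=\epsilon^2/2000$.

\begin{algorithm}[ht]
\caption{Tester-learner with error $(1+\mu)\OPT_k+\epsilon$}\label{alg:mult}
\begin{algorithmic}[1]
\STATE Let $H=0$ and $\alpha=\mu/8$.
\FOR{$\lfloor16/\epsilon^2\rfloor+1$ iterations}
\STATE\label{l:small} Estimate $T$ to within $\epsilon/8$. If the estimate is at most $3\epsilon/8$, return $\sign H$.
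\STATE Run Theorem~\ref{thm:add} on $\cD_H$ with accuracy $\alpha$ and density bound $4\Lambda/\epsilon$. Reject if it rejects. Otherwise let $g$ be its output.
\STATE Estimate $\Gamma(g)$ and $\Gamma(-\sign H)$ to within $\epsilon/4$.
\STATE\label{l:stop} If both estimates are below $\epsilon/2$, return $\sign H$.
\STATE Let $g'\in\{g,-\sign H\}$ have the larger estimate. Replace $H$ by $H+\frac\epsilon4g'$, truncated to $[-1,1]$.
\ENDFOR
\STATE Reject.
\end{algorithmic}
\end{algorithm}

\section{Analysis of Algorithm~\ref{alg:mult}}\label{sec:multAnalysis}

If line~\ref{l:small} is passed with an accurate estimate then $T\ge\epsilon/4$. A sample from $\cD_H$ then costs at most $4/\epsilon$ draws in expectation. We reject if a call needs more than $1/\delta$ times the resulting bound on its expected number of draws. The runtime is therefore as claimed.

There are at most $17/\epsilon^2$ iterations. Each has at most six failure events of probability $\delta$: three estimates, the cutoff, and the two failures in Theorem~\ref{thm:add}. With probability at least $9/10$ none occurs, and we assume this from now on.

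\begin{lemma}\label{lem:terminate}
The last line is never reached. If $D\le\Lambda\nu$, the algorithm does not reject.
\end{lemma}
\begin{proof}
The potential $\E(b-H)^2$ starts at $1$. At an update $\Gamma(g')\ge\epsilon/4$, so adding $\frac\epsilon4g'$ lowers the potential by $\frac\epsilon2\Gamma(g')-\frac{\epsilon^2}{16}\ge\frac{\epsilon^2}{16}$. Truncation does not raise it. Hence there are at most $16/\epsilon^2$ updates. If $D\le\Lambda\nu$, the marginal of $\cD_H$ is at most $D/T\le(4\Lambda/\epsilon)\nu$, so no call rejects.
\end{proof}

Every mistake of $\sign H$ has $\omega\ge1/2$. Thus a classifier returned in line~\ref{l:small} has error at most $2T\le\epsilon$. Now suppose that the algorithm returns in line~\ref{l:stop}, and fix $f\in\cC_k$. We have $\err_H(g)\le\err_H(f)+\alpha$, so by~\eqref{eq:gamma}
\begin{equation}\label{eq:stop}
\Gamma(f)\le4\alpha T+3\epsilon/4,\qquad\Gamma(\sign H)\ge-3\epsilon/4 .
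\end{equation}

\begin{lemma}\label{lem:fewTricky}
The tricky mass satisfies $T\le4\err(f)+3\epsilon/4$.
\end{lemma}
\begin{proof}
Since $\omega\le1$ we have $T\err_H(f)\le\err(f)$. So $\Gamma(f)\ge2T-4\err(f)$ by~\eqref{eq:gamma}. Combine this with~\eqref{eq:stop} and $4\alpha\le1$.
\end{proof}

\begin{lemma}\label{lem:final}
$\err(\sign H)\le\err(f)+2\alpha T+3\epsilon/4$.
\end{lemma}
\begin{proof}
Using $|H|\ge Hf$,
\[
1-2\err(\sign H)=\Gamma(\sign H)+\E|H|\ge\Gamma(\sign H)+1-2\err(f)-\Gamma(f).
\]
Now apply~\eqref{eq:stop}.
\end{proof}

With $\alpha=\mu/8$ the last two lemmas give $\err(\sign H)\le(1+\mu)\err(f)+\epsilon$ for every $f\in\cC_k$. This bound used no assumption on $\cD$, so Theorem~\ref{thm:main} follows from Theorem~\ref{thm:add}.

\section{Additive Error Algorithm}\label{sec:add}
\subsection{Intuition}

Call a distribution $D$ \emph{$L$-smooth} if $D\le e^L\nu$. We always take $L\ge1+\ln n$, and for Theorem~\ref{thm:add} we use $L=\ln(3n\Lambda)$. Think of $k$ and $\alpha$ as constants, so that the time allowed is $e^{O(L)}$. If we knew a subspace $V$ of dimension $O(L)$ containing the normals of a good classifier, we could guess the values of its halfspaces on $O(L)$ sample points, just as~\cite{KS09} guess the optimum on a small sample. We build $V$ with three procedures.

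A smooth distribution can be moved onto $\nu$ by displacements that are small in all but $O(L)$ directions. \textsc{Neutral} finds such directions by semidefinite programming. Its solution certifies that $D$ looks like $\nu$ in all orthogonal directions, whether or not $D$ is smooth.

Next, replace the component of $x$ orthogonal to $V$ by fresh noise. If this hardly changes the error of the optimal classifier, then $V$ is already good. Otherwise the discarded component has the wrong distribution on some cell defined by the label and a few halfspaces. \textsc{Refine} guesses the cell and runs \textsc{Neutral} on it. This brings $V$ closer to an optimal normal by a constant factor.

We can afford only a constant number of these guesses, and that may be too few: a smooth distribution can lie in a slab of width $e^{-L}$ around an optimal hyperplane, or in a far thinner one on the cube. Points far from the hyperplane are clear-cut, since the approximation from $V$ already puts them on the correct side. If narrowing the band of remaining points reduces its mass, we have made progress. If it does not, then almost all of the band lies in a narrower band. In that case \textsc{Jump} passes over all the intermediate scales at once, by a local search whose steps can be verified.

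\subsection{Properties of Reference Distributions}

Let $y,y'$ denote independent samples from $\nu$.

\begin{lemma}\label{lem:ref}
There is a constant $C_0\ge1$ with the following properties.
\begin{enumerate}
\item[(a)] $\E(a\cdot y)^{2j}\le(C_0j)^j|a|^{2j}$ for all vectors $a$ and integers $j\ge1$.
\item[(b)] For a unit vector $u$ and an interval $J$ of length $s$, $\Pr[u\cdot y\in J]\le C_0(s+\|u\|_\infty)$. In the continuous case this probability is at most $s$.
\item[(c)] For an orthogonal projection $\Pi$ of rank $r$, $\Pr[\,|\Pi(y-y')|^2\le r]\le C_0e^{-r/C_0}$.
\item[(d)] If $D$ is $L$-smooth and $0<\gamma\le1$, there are a coupling of $x\sim D$ with $y\sim\nu$ and a matrix $M\succeq0$ such that $\E(x-y)(x-y)^\top\preceq\gamma I+M$ and $\tr M\le C_0L/\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
An $L$-smooth $D$ has relative entropy $\mathrm{KL}(D\|\nu)\le L$.

In the continuous case, a $1$-Lipschitz function of $y$ or of $(y,y')$ has variance at most $1/c$, and it exceeds its mean by $t$ with probability at most $e^{-ct^2/2}$ \cite{Led01}. This gives (a). The function $|\Pi(y-y')|$ is $\sqrt2$-Lipschitz with second moment $2r$. For $r\ge4/c$ its mean is therefore at least $1.2\sqrt r$, which gives (c). A log-concave density on $\R$ with variance one is bounded by one~\cite{LV07}, which gives (b). The transportation inequality \cite{Tal96,OV00} provides a coupling with $\E|x-y|^2\le2\,\mathrm{KL}(D\|\nu)/c$. Take $M=\E(x-y)(x-y)^\top$ to get (d).

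In the cube case, (a), (b) and (c) follow from the inequalities of Khintchine, Berry--Esseen and Hanson--Wright~\cite{RV13} respectively. For (d) let $m_i=\E[x_i\mid x_1,\dots,x_{i-1}]$. The chain rule and Pinsker's inequality give $\sum_i\E m_i^2\le2L$. Take independent uniform $\xi_i\in[0,1]$. Set $x_i=1$ if and only if $\xi_i\le(1+m_i)/2$, and $y_i=1$ if and only if $\xi_i\le1/2$. Then $x_i-y_i-m_i$ is a martingale difference with conditional variance at most $2|m_i|$. Hence
\[
\E(a\cdot(x-y))^2\le2\,\E(a\cdot m)^2+4\sum_ia_i^2\,\E|m_i| .
\]
Since $4|m_i|\le\gamma+4m_i^2/\gamma$, we may take $M=2\,\E mm^\top+\frac4\gamma\mathrm{diag}(\E m_i^2)$. Its trace is at most $12L/\gamma$.
\end{proof}

We use two further standard facts. First, $O((v+\ln(1/\delta))/\kappa^2)$ samples estimate the probabilities of all sets in a class of VC dimension $v$ to within $\kappa$, with probability $1-\delta$ and under any distribution~\cite{AB99}. Boolean combinations of two halfspaces with normals in $V$ have VC dimension $O(\dim V+1)$. Second, every halfspace on the cube equals $\sign\ell$ for some $\ell$ with $|\ell|\ge1$ on the cube and a normal of length at most $B_n=2^{O(n\log n)}$ \cite{Mur71}.

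\subsection{Algorithm}

\paragraph{Conventions.} If any procedure rejects, the whole algorithm rejects. Every estimate uses fresh samples and fails with probability at most $\delta_0$, to be chosen in Section~\ref{sec:runtime}. To run a procedure \emph{on an event $Z$ at level $p$}, first estimate $\Pr[Z]$ to within $p/4$. If the estimate is below $3p/4$, the result is the subspace $\{0\}$. Otherwise run the procedure on the distribution conditioned on $Z$, with $L+\ln(2/p)$ in place of $L$. Conditional samples are obtained by filtering, with a cutoff as in Section~\ref{sec:multAnalysis}. When the estimate is accurate, the procedure is run if $\Pr[Z]\ge p$ and only if $\Pr[Z]\ge p/2$.

\paragraph{\textsc{Guess}$(V,\kappa)$.} Draw $O((\dim V+1)/\kappa^2)$ points and give them uniformly random signs. Use linear programming to return a consistent halfspace with normal in $V$. If there is none, return the empty set.

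\paragraph{\textsc{Neutral}$(\lambda)$.} Put $m=\lceil10C_0/\lambda^2\rceil$, $\gamma=\lambda^4/100$ and $\zeta=\frac\lambda{100}(\lambda^2/n)^m$. For each monomial $g$ of degree at most $2m$, compute an estimate $\hat g$ of $\E g(y)$ to within $\zeta$. Draw $x^{(1)},\dots,x^{(N)}$ from $D$, where $N$ is a sufficiently large constant power of $e^L(n/\lambda)^m/\delta_0$. Reject if some $|x^{(j)}|>N$.

A \emph{pseudo-expectation} is a linear functional $\pE$ on polynomials in $y$ of degree at most $2m$ such that $\pE1=1$ and $\pE g^2\ge0$ whenever $\deg g\le m$. Use the ellipsoid method to look for pseudo-expectations $\pE_1,\dots,\pE_N$ and a matrix $M\succeq0$ with
\begin{align}
&\Bigl|\frac1N\sum_j\pE_jg-\hat g\Bigr|\le3\zeta\quad\text{for all monomials $g$ of degree at most $2m$},\label{eq:sdp1}\\
&\frac1N\sum_j\pE_j(x^{(j)}-y)(x^{(j)}-y)^\top\preceq2\gamma I+M,\qquad\tr M\le2C_0L/\gamma.\label{eq:sdp2}
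\end{align}
Reject if no solution is found in $\mathrm{poly}(N)$ steps. Otherwise return the span of the eigenvectors of $M$ with eigenvalue above $\gamma$. Its dimension is $O(L/\lambda^8)$.

\paragraph{\textsc{Refine}$_{k,\alpha}(V)$.} Put
\[
\tau=1/\lceil17C_0k/\alpha\rceil,\qquad p=\tau^{5k},\qquad\eta=\tau^{10k},\qquad\lambda=\lambda(k,\alpha)=\tau^{17k}.
\]
Obtain halfspaces $h_1,h_1',\dots,h_k,h_k'$ from \textsc{Guess}$(V,\lambda)$. Choose a sign $\sigma$ and a standard basis vector $e_j$ uniformly at random. Let $Z'=\{b=\sigma\}\cap\bigcap_i(h_i\setminus h_i')$. Let $W$ be the result of \textsc{Neutral}$(\lambda)$ on $Z'$ at level $p/2$. Return $V+W+\spn(e_j)$.

\paragraph{\textsc{Jump}.} Let $\mathsf h$ be the binary entropy function in natural units. Fix a constant $0<\beta\le1/20$ with $\mathsf h(10\beta)\le1/(16C_0)$, and define the constants
\[
K_1=\frac2{\sqrt\beta},\qquad\rho=\frac1{64(K_1+1)},\qquad R=\frac{12C_0}\rho,\qquad C_1=8C_0(2+\ln(4C_0)).
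\]
Let $B=B_n$ in the cube case and $B=4e^L$ in the continuous case. Let $V_0$ be the result of \textsc{Neutral}$(\min\{\lambda(2,\frac14),\beta/4\})$, and let $\cZ$ be an empty list of vectors. A \emph{trial} consists of the following steps.
\begin{enumerate}
\item Let $V=V_0+\spn\cZ$. Apply \textsc{Refine}$_{2,1/4}$ to it $\lceil2\lambda(2,\frac14)^{-6}\ln(1/\rho)\rceil$ times in succession, obtaining $V'$. If $V'=V$, end the trial.
\item Choose a uniformly random unit vector $a\in V'\cap V^\perp$. Draw $O(\dim V'/\beta^2)$ points and choose a uniformly random subset $S$ of them.
\item Find $z\in V'$ and $\theta$ with $a\cdot z\ge16$ and $|z\cdot x+\theta|\le1$ for all $x\in S$. In the cube case require also that the coordinates of $z$ in an orthonormal basis of $V'$ lie in $[-B,B]$. If there is no solution, end the trial.
\item Estimate $\Pr[|z\cdot x+\theta|\le1]$ to within $\beta$. If the estimate is below $1-4\beta$, end the trial.
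\item Reject if $|z|>B\sqrt n$. Insert $z$ in $\cZ$. While some member of $\cZ$ is at distance less than $8$ from the span of the others, delete one such member. Then reject if $|\cZ|>C_1L$.
\end{enumerate}
Perform trials until $e^{C_2L}$ consecutive trials insert nothing, where $C_2$ is a large constant. Return $V_0+\spn\cZ$. Its dimension is $O(L)$.

\medskip

Algorithm~\ref{alg:add} combines these procedures. We will show that it has error $\OPT_k+6\alpha$, which gives Theorem~\ref{thm:add} after rescaling $\alpha$. The letter $Q$ stands for a quantity of size $(2k/\alpha)^{O(k)}$, not necessarily the same at each occurrence.

\begin{algorithm}[ht]
\caption{Tester-learner with additive error for $L$-smooth distributions}\label{alg:add}
\begin{algorithmic}[1]
\STATE Let $\alpha'=\alpha/k$, $\beta'=\beta/6$, $K=2/\sqrt{\alpha'\beta'}$ and $q=k\lceil2\lambda(k,\alpha)^{-6}\ln(6KR)\rceil$.
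\FOR{$e^{QL}\ln(2/\delta)$ independent \emph{attempts}}
\STATE\label{l:init} Let $V$ be the result of \textsc{Neutral}$(\min\{\lambda(k,\alpha),\alpha'\beta'/4\})$.
\FOR{$k(\lceil\ln(1/\alpha')/\beta'\rceil+1)$ \emph{rounds}}
\STATE\label{l:refine} Repeat $q$ times: replace $V$ by \textsc{Refine}$_{k,\alpha}(V)$.
\STATE\label{l:slab} Obtain $h,h'$ from \textsc{Guess}$(V,\alpha'\beta'/2)$.
\STATE\label{l:jump} Add to $V$ the result of \textsc{Jump} on $h\setminus h'$ at level $\alpha'/2$.
\ENDFOR
\STATE\label{l:cand} Obtain $h_1,\dots,h_k$ from \textsc{Guess}$(V,\alpha')$. Record the candidate $F(h_1,\dots,h_k)$ for a uniformly random Boolean function $F$.
\ENDFOR
\STATE Estimate the error of each candidate to within $\alpha/2$, and return one with the least estimate.
\end{algorithmic}
\end{algorithm}

\section{Analysis of Algorithm~\ref{alg:add}}\label{sec:addAnalysis}

\subsection{Runtime}\label{sec:runtime}

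\begin{lemma}\label{lem:insertions}
A call to \textsc{Jump} makes at most $n\log_2(B\sqrt n)$ insertions.
\end{lemma}
\begin{proof}
Let $\Phi$ be the volume of the parallelepiped spanned by $\cZ$, divided by $8^{|\cZ|}$. Initially $\Phi=1$. An inserted vector has $d(z,\spn\cZ)\ge a\cdot z\ge16$. So an insertion keeps $\cZ$ linearly independent and at least doubles $\Phi$. A deletion increases $\Phi$. Finally $\Phi\le(B\sqrt n)^n$.
\end{proof}

Each call to \textsc{Neutral}, \textsc{Refine} or \textsc{Jump} adds at most $QL$ dimensions, and an attempt makes at most $Q$ such calls directly. So all subspaces have dimension at most $QL$. Inside \textsc{Jump} they have dimension $O(L)$, for the value of $L$ passed to it. Each linear program has at most $QL$ variables and constraints, so it can be solved in time $e^{QL}$ by enumerating bases. By Lemma~\ref{lem:insertions} and $L\ge1+\ln n$, a call to \textsc{Jump} makes at most $e^{QL}$ trials.

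The total number of estimates and procedure calls is therefore at most $e^{QL}/\delta$, whatever $\delta_0$ is. We choose $\delta_0$ to be a small constant times $\delta^2e^{-QL}$. The runtime is then $e^{QL}\delta^{-O(1)}$, as required.

\subsection{Acceptance}

\begin{definition}
A subspace $W$ is \emph{$\lambda$-neutral} for $D$ if $|\E_De^{\im a\cdot x}-\E_\nu e^{\im a\cdot y}|\le\lambda$ for all $a\perp W$ with $|a|\le1/\lambda$.
\end{definition}

Neutrality is preserved when $W$ or $\lambda$ grows.

\begin{lemma}\label{lem:neutral}
Let $0<\lambda\le1/2$. If $D$ is $L$-smooth, \textsc{Neutral}$(\lambda)$ rejects with probability $O(\delta_0)$. For every $D$, it returns a subspace that is not $\lambda$-neutral with probability $O(\delta_0)$.
\end{lemma}
\begin{proof}
We count the numbers $\hat g$ as one estimate and assume that they are accurate.

Let $D$ be $L$-smooth. The test $|x^{(j)}|>N$ rejects with probability at most $e^Ln/N\le\delta_0$. Extend each $x^{(j)}$ to a pair $(x^{(j)},y^{(j)})$ by the coupling of Lemma~\ref{lem:ref}(d). Let $M$ be the matrix from that lemma and let $\pE_j$ be evaluation at $y^{(j)}$. By Lemma~\ref{lem:ref}(a), the terms averaged in~\eqref{eq:sdp1} have variance $m^{O(m)}$ and the entries averaged in~\eqref{eq:sdp2} have variance $O(e^L)$. By Chebyshev's inequality, with probability $1-\delta_0$ the constraints hold with $2\zeta$ in place of $3\zeta$ and $1.5\gamma$ in place of $2\gamma$. This slack lets us mix a little Gaussian measure into each $\pE_j$ and add a small multiple of $I$ to $M$. So the feasible region contains a ball of radius $2^{-\mathrm{poly}(N)}$. It lies in a ball of radius $\mathrm{poly}(N)$, and the ellipsoid method finds a solution.

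Now let $D$ be arbitrary. By the VC bound we may assume that, for all $a$ simultaneously, the empirical and true distribution functions of $a\cdot x$ differ by at most $\kappa=\lambda^3/200$. Suppose that $W$ is returned, and let $a\perp W$ with $|a|\le1/\lambda$.

A nonnegative univariate polynomial is a sum of squares. So $\pE_j\,g(a\cdot y)\ge0$ for every nonnegative univariate $g$ of degree at most $2m$. By the separation theorem, the vector $(\pE_j(a\cdot y)^r)_{1\le r\le2m}$ lies in the closed convex hull of the curve $(t,t^2,\dots,t^{2m})$. It is thus approximated as closely as we wish by the moments of a real random variable $Y_j$. Choose $j$ uniformly and put $X=a\cdot x^{(j)}$ and $Y=Y_j$. We have $a^\top(2\gamma I+M)a\le3\gamma/\lambda^2$. The absolute values of the coefficients of $(a\cdot y)^r$ sum to at most $(n/\lambda^2)^m$. Hence \eqref{eq:sdp1} and~\eqref{eq:sdp2} give
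\[
\E(X-Y)^2\le\lambda^2/25,\qquad|\E Y^r-\E(a\cdot y)^r|\le\lambda/20\quad(1\le r\le2m).
\]
The first bound implies $|\E e^{\im X}-\E e^{\im Y}|\le\lambda/5$. The second bound, Taylor's theorem and Lemma~\ref{lem:ref}(a) imply
\[
|\E e^{\im Y}-\E e^{\im a\cdot y}|\le\frac{(e-1)\lambda}{20}+\frac{2(C_0m/\lambda^2)^m}{(2m)!}\le\frac\lambda{10}+2\Bigl(\frac{C_0e^2}{4m\lambda^2}\Bigr)^m\le\frac\lambda5 .
\]

It remains to pass from the sample to $D$. Put $s=10/\lambda^2$. Since $\E X^2\le4/\lambda^2$, we have $\Pr[|X|\ge s]\le\lambda/25$. The function equal to $e^{\im t}$ on $(-s,s]$ and zero elsewhere has total variation $2s+2$. Integration by parts gives
\[
|\E e^{\im X}-\E_De^{\im a\cdot x}|\le(2s+2)\kappa+2\lambda/25+2\kappa\le\lambda/5 .
\]
The three errors add up to less than $\lambda$.
\end{proof}

A \emph{fault} is an inaccurate estimate, a cutoff of conditional sampling, or one of the two bad events of Lemma~\ref{lem:neutral}. By the choice of $\delta_0$, the probability of any fault in the whole algorithm is at most $\delta/2$.

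Call a vector $z$ \emph{thin} for $D$ if $\Pr[|z\cdot x+\theta|\le1]\ge1-5\beta$ for some $\theta$. In the absence of faults, every vector that reaches step 5 of a trial is thin.

\begin{lemma}\label{lem:fewThin}
Let $D$ be $L$-smooth. If $z_1,\dots,z_m$ are thin and each is at distance at least $8$ from the span of the others, then $m\le C_1L$.
\end{lemma}
\begin{proof}
By Markov's inequality, with probability at least $1/2$ a point $x\sim D$ lies outside at most $10\beta m$ of the $m$ slabs $\{|z_i\cdot x+\theta_i|\le1\}$. There are at most $e^{\mathsf h(10\beta)m}$ possibilities for the set of slabs that it misses. So some $t\ge m/2$ of the slabs have an intersection $A$ with
\[
\nu(A)\ge e^{-L}D(A)\ge\tfrac12e^{-L-m/(16C_0)} .
\]

Let $G$ be the matrix whose rows are the normals of these $t$ slabs. The $i$th diagonal entry of $(GG^\top)^{-1}$ is the inverse square of the distance from row $i$ to the span of the other rows. Hence $\tr(GG^\top)^{-1}\le t/64$, and $G$ has $r\ge t/2$ singular values whose square is at least $32$. Let $\Pi$ project onto the corresponding right singular vectors. For $y,y'\in A$,
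\[
|\Pi(y-y')|^2\le|G(y-y')|^2/32\le4t/32\le r .
\]
By Lemma~\ref{lem:ref}(c), $\nu(A)^2\le C_0e^{-m/(4C_0)}$. Comparing the two bounds gives $m/(8C_0)\le2L+\ln(4C_0)$.
\end{proof}

\begin{lemma}\label{lem:accept}
If $D$ is $L$-smooth and no fault occurs, Algorithm~\ref{alg:add} does not reject.
\end{lemma}
\begin{proof}
Conditioning on an event of probability at least $p/2$ multiplies the marginal by at most $2/p$, even if the event involves the label. So every procedure receives a distribution that is smooth with the parameter passed to it. Hence \textsc{Neutral} does not reject, and Lemma~\ref{lem:fewThin} shows that $|\cZ|\le C_1L$ after the deletions. In the cube case $|z|\le B\sqrt n$ by step 3. In the continuous case a thin $z$ satisfies $1/2\le2e^L/|z|$ by Lemma~\ref{lem:ref}(b), so $|z|\le B$.
\end{proof}

\subsection{Approximation}

From now on $\cD$ is arbitrary. We say that a procedure \emph{achieves} a property with probability $P$ if, with probability at least $P$, it rejects, or a fault occurs, or the property holds. Each lemma below will be applied conditionally on the past, so these probabilities multiply over successive calls. The goal is the following statement.

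\begin{lemma}\label{lem:attempt}
An attempt achieves a candidate of error at most $\OPT_k+5\alpha$ with probability $e^{-QL}$.
\end{lemma}

Theorem~\ref{thm:add} follows from it. With probability $1-\delta/2$ some attempt rejects, has a fault, or records such a candidate. With probability $1-\delta/2$ there is no fault, and then the final selection loses at most $\alpha$. Acceptance is Lemma~\ref{lem:accept}.

To prove Lemma~\ref{lem:attempt} we study the procedures in turn.

\begin{lemma}\label{lem:guess}
Fix a halfspace $h^*$ with normal in $V$. With probability $e^{-O((\dim V+1)/\kappa^2)}$, the output $h$ of \textsc{Guess}$(V,\kappa)$ satisfies $\Pr[h\ne h^*]\le\kappa$.
\end{lemma}
\begin{proof}
By the VC bound, with probability at least $1/2$ every halfspace with normal in $V$ that agrees with $h^*$ on the sample is within $\kappa$ of $h^*$. Each random sign independently agrees with $h^*$ with probability $1/2$.
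\end{proof}

\begin{lemma}\label{lem:tail}
If $V$ is $\lambda$-neutral with $\lambda\le1$, $u\perp V$ is a unit vector and $s\ge2$, then $\Pr[|u\cdot x|\ge s]\le2/s^2+2\lambda$.
\end{lemma}
\begin{proof}
For $|t|\le1$ we have $1-\E\cos(tu\cdot x)\le1-\E\cos(tu\cdot y)+\lambda\le t^2/2+\lambda$. Substitute this in the standard inequality $\Pr[|X|\ge s]\le\frac s2\int_{-2/s}^{2/s}(1-\E\cos tX)\,dt$.
\end{proof}

Let $\ell_1,\dots,\ell_k$ be affine functions with normals $w_1,\dots,w_k$. Index $i$ is \emph{active} for $V$ if $w_i\notin V$. Its \emph{residual} is then the unit vector $u_i=(w_i-\Pi_Vw_i)/d(w_i,V)$. Put $\tilde x=\Pi_Vx+\Pi_{V^\perp}y$, where $y\sim\nu$ is independent of $(x,b)$.

\begin{definition}
The subspace $V$ is \emph{$\alpha$-faithful} to $\ell_1,\dots,\ell_k$ if $\|u_i\|_\infty\le\alpha/C_0$ for every active $i$, and the distributions of
\[
(b,\sign\ell_1(x),\dots,\sign\ell_k(x))\quad\text{and}\quad(b,\sign\ell_1(\tilde x),\dots,\sign\ell_k(\tilde x))
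\]
are within total variation distance $\alpha$.
\end{definition}

If no index is active then $V$ is faithful. In the next two lemmas $\tau,p,\eta,\lambda$ are the parameters of \textsc{Refine}$_{k,\alpha}$. Note that $k\tau\le1/17$.

\begin{lemma}\label{lem:fourier}
Let $X,Y$ be random vectors in $\R^r$, where $r\le k$ and $\E Y_i^2=1$ for all $i$. Suppose that $|\E e^{\im t\cdot X}-\E e^{\im t\cdot Y}|\le\eta$ whenever $\|t\|_\infty\le1/\eta$. Then $X$ and $Y$ can be coupled so that $\Pr[\|X-Y\|_\infty>2\tau]\le2\tau$.
\end{lemma}
\begin{proof}
Let $G$ be an independent standard Gaussian vector, and let $\Delta$ be the difference of the two characteristic functions. By Fourier inversion the densities of $X+\tau^2G$ and $Y+\tau^2G$ differ at every point by at most
\[
\tau^{-2r}\,\E|\Delta(G/\tau^2)|\le\tau^{-2k}\bigl(\eta+2k\eta^2/\tau^4\bigr)\le2\tau^{8k}.
\]
The vector $Y+\tau^2G$ lies outside $[-1/\tau,1/\tau]^r$ with probability at most $2k\tau^2$. So the total variation distance between the two sums is at most $2\tau^{8k}(2/\tau)^k+2k\tau^2\le\tau$. Couple the sums optimally, and draw the summands from their conditional distributions given the sums. Each of the two noise vectors has a coordinate of absolute value above $\tau$ with probability at most $k\tau^2$.
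\end{proof}

\begin{lemma}\label{lem:refine}
Suppose that $V$ is $\lambda$-neutral for $D$ and is not $\alpha$-faithful to $\ell_1,\dots,\ell_k$. With probability $e^{-Q(L+\dim V)}$, \textsc{Refine}$_{k,\alpha}(V)$ achieves a subspace $V'$ such that $d(w_i,V')^2\le(1-\lambda^6)\,d(w_i,V)^2$ for some $i$ that is active for $V$.
\end{lemma}
\begin{proof}
Scale the active functions so that $d(w_i,V)=1$. Then $d(w_i,V')^2=1-|\Pi_{V'}u_i|^2$, so we need $|\Pi_{V'}u_i|\ge\lambda^3$ for some active $i$. If some residual has a coordinate of absolute value above $\tau$, the random vector $e_j$ does this with probability $1/n$. So assume that $\|u_i\|_\infty\le\tau\le\alpha/C_0$ for all active $i$.

Let $g_i$ be the projection of $\ell_i$ on $V$. For active $i$ put $X_i=u_i\cdot x$ and $Y_i=u_i\cdot y$, so that
\[
\ell_i(x)=g_i(x)+X_i,\qquad\ell_i(\tilde x)=g_i(x)+Y_i .
\]
For inactive $i$ we have $\ell_i(\tilde x)=\ell_i(x)$. Cut the real line at the multiples of $\tau$ in $[-1/\tau,1/\tau]$, into intervals open on the left. A \emph{cell} is an event that specifies $b$, the sign of each inactive $\ell_i(x)$, and the interval containing each active $g_i(x)$. There are at most $2(2/\tau^2+2)^k\le\tau^{-4k}$ cells. So the cells of probability less than $p$ have total probability at most $\tau$.

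We claim that there are a cell $Z$ with $\Pr[Z]\ge p$ and a vector $a=\sum_it_iu_i$ with $\|t\|_\infty\le1/\eta$ such that
\begin{equation}\label{eq:witness}
\bigl|\E[e^{\im a\cdot x}\mid Z]-\E e^{\im a\cdot y}\bigr|>\eta .
\end{equation}
Suppose not, and condition on any cell of probability at least $p$. Lemma~\ref{lem:fourier} couples $X$ with a copy $Y'$ of $Y$. Let $c_i$ be a finite endpoint of the interval containing $g_i(x)$. Call a real number $v$ \emph{unsafe} for $i$ if the interval is bounded and $|c_i+v|\le3\tau$, or if it is unbounded and $|v|\ge1/(2\tau)$. By Lemma~\ref{lem:ref}(b) and Chebyshev's inequality, each of $Y_i$ and $Y_i'$ is unsafe with probability at most $7C_0\tau$.

If $Y_i$ is safe then $\sign\ell_i(\tilde x)=\sign(c_i+Y_i)$. If $Y_i'$ is safe and $|X_i-Y_i'|\le2\tau$ then $\sign\ell_i(x)=\sign(c_i+Y_i')$. Since $Y$ and $Y'$ have the same distribution, the two sign patterns are within total variation distance $2\tau+14C_0k\tau$ on this cell. Averaging over all cells bounds the distance by $3\tau+14C_0k\tau\le\alpha$. Then $V$ is faithful, which is a contradiction. This proves the claim.

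The cell $Z$ has the form $\{b=\sigma\}\cap\bigcap_i(h_i\setminus h_i')$ with all normals in $V$. By Lemma~\ref{lem:guess}, with probability $e^{-Q(\dim V+1)}$ the guessed event satisfies $\Pr[Z\triangle Z']\le2k\lambda\le p\eta/8$. In that case $\Pr[Z']\ge p/2$, and the distributions conditioned on $Z$ and on $Z'$ are within total variation distance $\eta/8$. Barring a rejection or a fault, $W$ is $\lambda$-neutral for the marginal conditioned on $Z'$.

Write $a=a'+a''$ with $a'=\Pi_{V'}a$. Since $a\perp V$ and $V\subseteq V'$, we have $a'\perp V$. Also $a''\perp W$ and $|a''|\le k/\eta\le1/\lambda$. Suppose that $|a'|\le\lambda^2$. Lemma~\ref{lem:tail} gives $\Pr[|a'\cdot x|>\lambda]\le4\lambda$, so the conditional probability of this event given $Z'$ is at most $8\lambda/p$. Now pass from $Z$ to $Z'$, from $a$ to $a''$, from $x$ to $y$, and from $a''$ back to $a$. This bounds the left side of~\eqref{eq:witness} by
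\[
\eta/4+(\lambda+16\lambda/p)+\lambda+\lambda^2<\eta ,
\]
which is a contradiction. Hence $|a'|>\lambda^2$, and some active $i$ has $|\Pi_{V'}u_i|\ge\lambda^2\eta/k\ge\lambda^3$.
\end{proof}

\begin{lemma}\label{lem:jump}
Let $\ell$ be an affine function with normal $w$ and $\Pr[|\ell(x)|\le1]\ge1-\beta$. In the cube case assume also that $|w|\le B_n$. With probability $1/2$, \textsc{Jump} achieves a subspace at distance at most $R$ from $w$.
\end{lemma}
\begin{proof}
Consider a trial that starts with $d=d(w,V)>R$. We show that it achieves an insertion with probability $e^{-O(L)}$. This suffices. By Lemma~\ref{lem:insertions} the list passes through $e^{O(L)}$ states, so for large $C_2$ the probability of stopping without a fault in a state with $d>R$ is below $1/2$.

A subspace at distance $d'\ge12C_0$ from $w$ is not $\frac14$-faithful to the pair $\ell+2,\ \ell-1$. If it were, Lemma~\ref{lem:ref}(b) would give
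\[
1-\beta\le\Pr[-2<\ell(x)\le1]\le\tfrac14+\Pr[-2<\ell(\tilde x)\le1]\le\tfrac14+3C_0/d'+\tfrac14\le\tfrac34 .
\]
So Lemma~\ref{lem:refine} applies to each call in step 1 until the distance drops below $12C_0$. The number of calls is constant. With probability $e^{-O(L)}$ they achieve $d(w,V')\le\max\{12C_0,\rho d\}=\rho d$.

Let $\ell^*$ be the projection of $\ell$ on $V'$ divided by $(K_1+1)\rho d$, and let $z^*$ be its normal. By Lemma~\ref{lem:tail}, $\ell$ and its projection differ by more than $K_1\rho d$ with probability at most $\beta$. Since $\rho d\ge1$, it follows that
\[
\Pr[|\ell^*(x)|\le1]\ge1-2\beta,\qquad|z^*|\le|w|,\qquad d(z^*,V)\ge\frac{1-\rho}{(K_1+1)\rho}\ge32 .
\]

The following three events hold together with probability $e^{-O(L)}$.
\begin{itemize}
\item $a\cdot z^*\ge d(z^*,V)/2$. The unit sphere of $\R^r$ is covered by $3^r$ caps of Euclidean radius one, so this has probability at least $3^{-\dim V'}$.
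\item The sample of step 2 estimates the probabilities of all slabs with normal in $V'$ to within $\beta/2$.
\item $S$ is exactly the set of sample points with $|\ell^*(x)|\le1$.
\end{itemize}
Then $\ell^*$ is feasible in step 3. The slab of any feasible solution contains $S$, so it has probability at least $1-3\beta$. It passes step 4, and step 5 rejects or inserts it.
\end{proof}

We now follow one attempt of Algorithm~\ref{alg:add}. Fix a \emph{target} $F^*(\sign\ell_1,\dots,\sign\ell_k)$ of error at most $\OPT_k+\alpha$. In the cube case choose each $\ell_i$ with $|\ell_i|\ge1$ on the cube and $|w_i|\le B_n$. In the continuous case choose it with $\Pr[\ell_i(x)=0]=0$. This is possible because $\{\ell_i>\xi\}$ increases to $\{\ell_i>0\}$ as $\xi\downarrow0$, and $\ell_i(x)$ has only countably many atoms.

For an active index define the \emph{band mass}
\[
T_i(V)=\Pr\bigl[\,|\ell_i(x)|\le d(w_i,V)/(2R)\bigr].
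\]
It does not increase when $V$ grows. To \emph{retire} index $i$ is to replace $\ell_i$ in the target by a function with normal in the current subspace whose sign differs from that of $\ell_i$ with probability at most $2\alpha'$. This is a step of the analysis only. A retired index stays inactive, so the error of the target never exceeds $\OPT_k+3\alpha$.

\begin{definition}
A subspace $V$ is \emph{good} if there are halfspaces $h_1,\dots,h_k$ with normals in $V$ such that $F^*(h_1,\dots,h_k)$ has error at most $\OPT_k+4\alpha$.
\end{definition}

A subspace containing a good subspace is good.

\begin{lemma}\label{lem:good}
If $V$ is $\alpha$-faithful to the functions of the current target, then $V$ is good.
\end{lemma}
\begin{proof}
The target evaluated at $\tilde x$ differs from $b$ with probability at most $\OPT_k+4\alpha$. The same holds for some fixed value of $y$. For fixed $y$, each $\ell_i(\tilde x)$ is an affine function of $x$ with normal $\Pi_Vw_i$.
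\end{proof}

\begin{lemma}\label{lem:round}
Let a round start with $V$ and end with $V''$. With probability $e^{-QL}$ it achieves one of the following.
\begin{enumerate}
\item $V''$ is good.
\item Some index that is active for $V$ can be retired.
\item Some index that is active for $V$ has $T_i(V)>\alpha'$ and $T_i(V'')\le(1-\beta')T_i(V)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V'$ be the subspace after line~\ref{l:refine}. By Lemmas~\ref{lem:refine} and~\ref{lem:good}, with probability $e^{-QL}$ that line achieves either a good subspace or a reduction of some distance in each of its $q$ calls. In the second case some index $i$ is served at least $q/k$ times, so $d(w_i,V')\le d(w_i,V)/(6KR)$. Write
\[
\ell=\ell_i,\qquad t(s)=\Pr[|\ell(x)|\le s],\qquad s_0=d(w_i,V)/(2R),\qquad T=t(s_0)=T_i(V).
\]
Let $g$ be the projection of $\ell$ on $V'$. We have $K\,d(w_i,V')\le s_0/3$. So line~\ref{l:init} and Lemma~\ref{lem:tail} give
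\begin{equation}\label{eq:close}
\Pr[\,|\ell(x)-g(x)|\ge s_0/3]\le\alpha'\beta' .
\end{equation}

If $T\le\alpha'$, then \eqref{eq:close} shows that $\sign g\ne\sign\ell$ with probability at most $2\alpha'$, and we retire $i$. So let $T>\alpha'$. If $t(s_0/3)\le(1-\beta')T$, the third outcome holds because $T_i(V'')\le t(s_0/3)$.

Finally suppose that $t(s_0/3)>(1-\beta')T$. Let $s$ be the least number with $t(s)\ge(1-\beta')T$. It exists because $t$ is right-continuous. By the choice of the target, $0<s\le s_0/3$, and $s\ge1$ in the cube case. Consider the slab $A=\{-2s_0/3<g(x)\le2s_0/3\}$. Outside the event in~\eqref{eq:close},
\[
\{|\ell|\le s_0/3\}\subseteq A\subseteq\{|\ell|\le s_0\}.
\]
By Lemma~\ref{lem:guess}, with probability $e^{-QL}$ the set $A'=h\setminus h'$ of line~\ref{l:slab} has $\Pr[A\triangle A']\le\alpha'\beta'\le\beta'T$. Then
\[
\Pr[A']\ge(1-3\beta')T\ge T/2,\qquad\Pr[A'\text{ and }|\ell|>s]\le2\beta'T+(T-t(s))\le3\beta'T .
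\]
So \textsc{Jump} is run in line~\ref{l:jump}, and $\Pr[|\ell|\le s\mid A']\ge1-6\beta'=1-\beta$. Apply Lemma~\ref{lem:jump} to $\ell/s$. With probability $1/2$ it achieves $d(w_i,V'')\le Rs$. Then $T_i(V'')\le t(s/2)<(1-\beta')T$ by the minimality of $s$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:attempt}]
There are at most $Q$ rounds, so with probability $e^{-QL}$ all of them achieve an outcome of Lemma~\ref{lem:round}. For each index the third outcome occurs at most $\lceil\ln(1/\alpha')/\beta'\rceil$ times and the second at most once. So by the last round either the first outcome has occurred or every index has been retired. In both cases the final subspace is good. By Lemma~\ref{lem:guess}, with probability $2^{-2^k}e^{-QL}$ line~\ref{l:cand} chooses $F^*$ and approximates each of the $k$ halfspaces witnessing goodness to within $\alpha'$. That candidate has error at most $\OPT_k+5\alpha$.
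\end{proof}

This completes the proof of Theorem~\ref{thm:add}, and with it the proofs of Theorems~\ref{thm:half} and~\ref{thm:main}.

\end{document}
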